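\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pc}{\widetilde{\mathcal P}}

\begin{document}
\title{\textbf{Edwards--Wilkinson and KPZ Fluctuations of a Quantum Wave Packet in a Markov Potential}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation on $\Z$ with a potential that is refreshed independently at each site at Poisson times. Its noise-averaged position distribution is known to be diffusive, with some diffusion constant $D$. We determine the fluctuations caused by the realization of the noise, at every non-zero coupling. The centre of the wave packet moves on the scale $t^{1/4}$ and is asymptotically Gaussian with variance $\sqrt{Dt/\pi}$. This proves, for this model, the exponent predicted for directed waves in 1992. The distribution function of the position has Edwards--Wilkinson fluctuations of size $t^{-1/4}$. At distances of order $t^{3/4}$, the centred logarithm of its tail converges to the narrow wedge solution of the KPZ equation. All three limits depend on the model only through $D$.

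\medskip\noindent
AMS subject classification. 60K37, 60F17, 60H15, 82C44
\end{abstract}

\section{Introduction}
\subsection{Overview}
A one-dimensional random walk in an i.i.d.\ space-time environment is diffusive, but the environment remains visible at the next order. The quenched mean has Gaussian fluctuations of size $t^{1/4}$, which belong to the Edwards--Wilkinson (EW) class. This was proved on the lattice by Bal\'azs, Rassoul-Agha and Sepp\"al\"ainen \cite{BRS}, and for the Howitt--Warren flows by Yu \cite{Yu}. The mechanism is as follows. The quenched mean is a martingale in the time of the environment, its bracket counts the collisions of two walkers in the same environment, and four walkers show that the bracket concentrates. At distances of order $t^{3/4}$ the same collisions produce the Kardar--Parisi--Zhang (KPZ) equation. This was predicted in \cite{LT,BL} and proved by Das, Drillick and Parekh \cite{DDP1,DDP2}; see \cite{DPS} for recent work on the averaging process. In all these models the quenched distribution is propagated by non-negative kernels.

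The corresponding question for waves is open. For a lattice Schr\"odinger equation with a potential that fluctuates in time, diffusion of the \emph{averaged} density $\E|\psi_t(x)|^2$ goes back to \cite{OE} for white noise. For Markov potentials it was proved by Kang and Schenker \cite{KS}, using a formula of Pillet \cite{Pil}, and extended in \cite{Sch,STZ}. These results bound the displacement of the centre $\sum_x x|\psi_t(x)|^2$ only by $O(t^{1/2})$, and their reliance on averaging is pointed out in \cite[Section 1]{Sch}. In physics the motion of the centre was studied under the name of directed waves. After an initial prediction of superdiffusion \cite{FGZ}, the simulations of Bouchaud, Touati and Sornette \cite{BTS} and of Saul, Kardar and Read \cite{SKR} indicated the exponent $1/4$. The model of \cite{SKR}, analysed further in \cite{FY}, replaces the Schr\"odinger equation by independent random scattering matrices, for which the averages reduce to classical random walks. We know of no proof of the exponent for a Schr\"odinger equation, and of no EW or KPZ limit for one.

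In this paper we carry the mechanism of \cite{BRS,Yu} over to the model of Pillet, Kang and Schenker. We obtain the exponent $1/4$ with its limit law, the EW limit and the KPZ limit. No weak coupling limit is taken.

\subsection{The Markov--Schr\"odinger equation and its quenched mean}
Let $\nu$ be a probability measure with support $S\subset[-1,1]$, mean zero and positive variance, and let $\Omega=S^{\Z}$. Let $\mathcal P$ be a Poisson process on $\R_+\times\Z\times S$ with intensity $ds\otimes(\text{counting measure})\otimes\nu$. The \emph{noise} $(\omega_t)$ starts from $\omega_0\sim\nu^{\Z}$, independent of $\mathcal P$. At each atom $(s,w,a)$ of $\mathcal P$, the coordinate $\omega(w)$ is replaced by $a$. For $\nu$ uniform on $\{-1,1\}$ this is the flip process of \cite{KS}.

Fix real numbers $\kappa,\lambda\ne0$ and a finitely supported unit vector $\psi_0\in\ell^2(\Z)$, and solve
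\begin{equation}\label{SE}
i\partial_t\psi_t=H(\omega_t)\psi_t,\qquad H(\omega)\psi(x)=\kappa\big(\psi(x+1)+\psi(x-1)\big)+\lambda\omega(x)\psi(x).
\end{equation}
Other refreshing rates are covered by a change of time. For small real $z$ the limit
\begin{equation}\label{Lam}
\Lambda(z)=\lim_{t\to\infty}\frac1t\log\E\sum_xe^{zx}|\psi_t(x)|^2
\end{equation}
exists and is analytic, with $\Lambda(0)=\Lambda'(0)=0$ and $D:=\Lambda''(0)>0$; see Section 2.3. This $D$ is the diffusion constant: the averaged position distribution is asymptotic to
\[
g_t(y)=(2\pi Dt)^{-1/2}e^{-y^2/(2Dt)}.
\]
The analogue of the quenched mean is the centre $\bar X_t=\sum_xx|\psi_t(x)|^2$.

\begin{thm}\label{T1}
As $N\to\infty$, the process $(N^{-1/4}\bar X_{Nt})_{t\ge0}$ converges weakly in $C[0,\infty)$ to $\big((D/\pi)^{1/4}B_{\sqrt t}\big)_{t\ge0}$, where $B$ is a standard Brownian motion. Moreover $\E\bar X_t^2\sim\sqrt{Dt/\pi}$ as $t\to\infty$.
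\end{thm}

\subsection{The height function}
The probability of finding the particle to the right of $x\in\R$, given the noise, is
\[
\Phi_t(x)=\sum_{y\ge x}|\psi_t(y)|^2 .
\]
Its time increments are integrated currents, so it plays the role of a height function. Let $\xi$ be space-time white noise on $\R_+\times\R$.

\begin{thm}\label{T2}
The finite dimensional distributions of
\[
N^{1/4}\Big(\Phi_{Nt}(y\sqrt N)-\int_y^\infty g_t(y')\,dy'\Big),\qquad t>0,\ y\in\R,
\]
converge to those of $\mathfrak h(t,y)=\sqrt D\int_0^t\!\int g_{t-s}(y-y')g_s(y')\,\xi(ds,dy')$. This is the solution of the EW equation $\partial_t\mathfrak h=\frac D2\partial_y^2\mathfrak h+\sqrt D\,g\,\xi$ started from zero.
\end{thm}

For $\beta>0$ let $Z$ solve the multiplicative stochastic heat equation
\begin{equation}\label{SHE}
Z_t(y)=g_t(y)+\beta\sqrt D\int_0^t\!\!\int g_{t-s}(y-y')Z_s(y')\,\xi(ds,dy').
\end{equation}
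We take the solution given by the Wiener chaos expansion \cite{BC}. It is continuous in mean square for $t>0$, and $\int\E Z_t(y)^2dy\le Ct^{-1/2}$ on bounded time intervals. It is positive \cite{Mue}, and $\log Z$ is the narrow wedge solution of the KPZ equation.

\begin{thm}\label{T3}
Let $\beta>0$, $\theta=\beta N^{-1/4}$ and $x_N(t,y)=Nt\Lambda'(\theta)+y\sqrt N$. The finite dimensional distributions of
\[
\theta\sqrt N\,e^{\theta x_N(t,y)-Nt\Lambda(\theta)}\,\Phi_{Nt}\big(x_N(t,y)\big),\qquad t>0,\ y\in\R,
\]
converge to those of $Z_t(y)$.
\end{thm}

\begin{remark}
(i) We have $x_N(t,y)=D\beta tN^{3/4}+O(\sqrt N)$. By scaling and \cite{ACQ}, the law of $(\log Z_t(0)+D\beta^4t/24)/(D\beta^4t/2)^{1/3}$ tends to the GUE Tracy--Widom law as $\beta\to\infty$. That law therefore appears in the tail of the wave packet if first $N\to\infty$ and then $\beta\to\infty$.

(ii) For classical walks the noise strength is a second parameter, such as the stickiness in \cite{Yu}. Here unitarity fixes it, through Proposition \ref{eig}(iii).

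(iii) We do not treat higher dimensions, static background potentials, or distances much larger than $t^{3/4}$.
\end{remark}

The obstacle to following \cite{Yu} is interference. The density $|\psi_t|^2$ does not evolve autonomously, and there is no Markovian two-point motion. We use instead the tensor powers $\psi_t^{\otimes m}$, which we call $m$ replicas. Their averaged evolution is dissipative, although only indirectly. A modified norm, in the spirit of hypocoercivity \cite{DMS}, turns this into a Nash inequality \cite{Nash}. The same dissipation identifies the collision term: any local two-replica observable of mean trace zero is negligible. This is a form of the Boltzmann--Gibbs principle \cite{BR}. The one-replica spectral gap and its perturbation are due to \cite{KS}, and we need a version that is uniform in the noise. The passage to \eqref{SHE} through a mild equation and a martingale problem follows the scheme of \cite{BG,DDP1}.

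Section 2 contains the replica estimates and constructs exponential martingales. Section 3 bounds the collision density and identifies the bracket. Sections 4, 5 and 6 prove the three theorems. Two computations are deferred to the appendices.

\section{Replica preliminaries}
Constants $c,C>0$ may depend on $\kappa,\lambda,\nu,\psi_0$ and on the number of replicas or the order of a moment. Further dependence is shown by subscripts. We write $\mathbf E$ for the average over $\omega\sim\nu^\Z$, $\E_\omega$ for expectation when $\omega_0=\omega$, and $(\mathcal F_t)$ for the filtration of $(\omega_0,\mathcal P)$. The position operator is $X$, the propagator of \eqref{SE} is $U_t$, and $H_0$ is the hopping part of $H$. If $\omega^{w,a}$ is $\omega$ with $\omega(w)$ replaced by $a$, we set $\nabla_{w,a}A(\omega)=A(\omega^{w,a})-A(\omega)$.

\subsection{Locality}
For complex $|z|\le1$ let $H^z=e^{zX/2}He^{-zX/2}$ and $U^z_t=e^{zX/2}U_te^{-zX/2}$. Since $\|H^z-H\|\le C|z|$, we have $\|U_t^z\|\le e^{C|z|t}$. Expanding in the hopping term writes $U^z_t(x,y)$ as a sum over nearest-neighbour paths from $y$ to $x$. The potential enters only through a phase determined by the visited sites, and the paths with $n$ jumps have total weight at most $(Ct)^n/n!$. Hence
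\begin{equation}\label{loc}
|U^z_t(x,y)|\le e^{Ct-|x-y|},\qquad |U^z_t(x,y)-U'^z_t(x,y)|\le2e^{Ct-\max(r,|x-y|)},
\end{equation}
where $U'$ belongs to any noise path that agrees with the first on $[x-r,x+r]$ up to time $t$.

We always couple copies of the noise by using the same $\mathcal P$. Coordinates that agree initially then agree forever. Also, any two copies agree on an interval $I$ from time $b$ on, except with probability at most $|I|e^{-b}$.

\subsection{Dissipation for replicas}
Let $\mathcal H_m$ be the symmetric subspace of $\ell^2(\Z^m)$. It has an orthonormal basis indexed by occupation numbers $n=(n_x)$ with $\sum n_x=m$. The operator $H$ acts on it as the sum of its $m$ one-particle copies. Let $\mathcal X_m$ be the space of $\omega$-dependent Hilbert--Schmidt operators on $\mathcal H_m$, with $\langle A,A'\rangle=\mathbf E\Tr A^*A'$, and put
\[
T_tA(\omega)=\E_\omega\big[(U_t^{\otimes m})^*A(\omega_t)U_t^{\otimes m}\big].
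\]
By the Feynman--Kac formula of \cite{Pil} (see \cite[Section 3]{KS}), this is a contraction semigroup with generator
\[
L=i\mathcal A+i\mathcal V-\mathcal B,\qquad\mathcal A=[H_0,\cdot\,],\quad\mathcal V=[H-H_0,\cdot\,],\quad\mathcal B=-\sum_w\int\nabla_{w,a}\,\nu(da).
\]
Here $\mathcal A$ and $\mathcal V$ are bounded and self-adjoint. The operator $\mathcal B$ is self-adjoint, vanishes on constants, and is at least $1$ on their orthogonal complement. The adjoint $T_t^*$ is the same semigroup with $H$ replaced by $-H$.

We also use the space $\mathcal K$ of one-particle kernels $A(\omega)(x,y)$ that are covariant under simultaneous shifts of $\omega,x,y$. Put $\tr A=\mathbf EA(0,0)$ and $\langle A,A'\rangle=\tr A^*A'$. By stationarity $\tr$ is cyclic, and the preceding statements hold on $\mathcal K$ with $m=1$.

In either space write $A=A^0+A^1+A^2$. Here $A^0$ and $A^1$ are the diagonal and off-diagonal parts of $\mathbf EA$, and $A^2=A-\mathbf EA$. Define
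\[
\mathcal D(A)=\|\mathcal AA^0\|^2+\|A^1\|^2+\|A^2\|^2 .
\]
The next lemma is proved in Appendix A.

\begin{lem}\label{hypo}
On $\mathcal X_m$ and on $\mathcal K$ there is a continuous quadratic form $\mathcal E$ such that $\frac12\|A\|^2\le\mathcal E(A)\le2\|A\|^2$ and
\[
\mathcal E(T_tA)+c\int_s^t\mathcal D(T_rA)\,dr\le\mathcal E(T_sA),\qquad s\le t.
\]
\end{lem}

\begin{lem}\label{nash}
(i) If $A\in\mathcal X_m$ and $\mathbf E(\Tr|A|)^2\le1$, then
\[
\|T_tA\|^2+\int_t^\infty\mathcal D(T_sA)\,ds\le C(1+t)^{-m/2}.
\]
The same holds for $T^*_t$.

(ii) On $\mathcal K$ we have $\|T_tA-(\tr A)\mathbf 1\|\le Ce^{-ct}\|A\|$.
\end{lem}
\begin{proof}
(i) The hypothesis is preserved by $T_t$, by Jensen's inequality and stationarity. It implies $\|A\|\le1$ and $\sum_n|a(n)|\le1$, where $a(n)=A^0(n,n)$. We have
\begin{equation}\label{dir}
\|\mathcal AA^0\|^2=\sum_{n,n'}|H_0(n,n')|^2|a(n)-a(n')|^2 .
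\end{equation}
The entry $|H_0(n,n')|$ lies in $[|\kappa|,m|\kappa|]$ if $n'$ arises from $n$ by moving one particle one step, and is zero otherwise. So \eqref{dir} is comparable to the Dirichlet form of $a$, viewed as a symmetric function on $\Z^m$. Nash's inequality on $\Z^m$, namely $\|a\|_2^{2+4/m}\le C\|\nabla a\|_2^2\|a\|_1^{4/m}$, gives $\|A^0\|^{2+4/m}\le C\mathcal D(A)$. The same bound for $A^1+A^2$ follows from $\|A\|\le1$. Thus $\mathcal E(T_tA)^{1+2/m}\le C\mathcal D(T_tA)$, and Lemma \ref{hypo} gives both bounds.

(ii) Here $A^0=(\tr A)\mathbf 1$, so $\mathcal D(A)=\|A-(\tr A)\mathbf 1\|^2$. Since $T_t\mathbf 1=T_t^*\mathbf 1=\mathbf 1$, it suffices to apply Lemma \ref{hypo} on the complement of $\mathbf 1$.
\end{proof}

\subsection{Exponential martingales}
On $\mathcal K$ let $T^z_tA(\omega)=\E_\omega[(U_t^{\bar z})^*A(\omega_t)U_t^z]$. Its generator $L_zA=i(H^{-z}A-AH^z)-\mathcal BA$ is a bounded analytic perturbation of $L$.

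\begin{prop}\label{eig}
There are $\alpha>0$, a disc around $0$, an analytic function $\Lambda$ on it, and kernels $h_z\in\mathcal K$ with entries analytic in $z$ and continuous in $\omega$, with the following properties.
\begin{enumerate}
\item[(i)] $\Lambda(0)=0$, $h_0=\mathbf 1$, $\Lambda(\bar z)=\overline{\Lambda(z)}$, $h_{\bar z}=h_z^*$, and $T^z_th_z(\omega)=e^{t\Lambda(z)}h_z(\omega)$ for all $t$ and $\omega$.
\item[(ii)] For $0\le j\le3$, uniformly in $z,\omega,a$,
\[
|\partial_z^jh_z(x,y)|\le Ce^{-2\alpha|x-y|},\qquad|\partial_z^j\nabla_{w,a}h_z(x,y)|\le Ce^{-2\alpha(|x-w|+|y-w|)}.
\]
\item[(iii)] $\Lambda'(0)=0$, and the self-adjoint kernel $\chi=\partial_zh_z|_{z=0}$ satisfies
\[
\Tr\nabla_{w,a}\chi=0,\qquad D:=\Lambda''(0)=\mathbf E\int\Tr(\nabla_{0,a}\chi)^2\,\nu(da)>0 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{nash}(ii) and analytic perturbation theory for $T^z_1$, for small $z$ and integer $n$ we have $T_n^z=e^{n\Lambda(z)}\Pi_z+O(e^{-cn})$ on $\mathcal K$. Here $\Pi_z$ is an analytic rank-one projection that commutes with the semigroup. Put $h_z=\Pi_z\mathbf 1$. Since $(T_t^zA)^*=T_t^{\bar z}A^*$, this gives (i) for almost every $\omega$. Moreover
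\[
h_z=\mathbf 1+\sum_{n\ge0}A_n,\qquad A_n=e^{-(n+1)\Lambda}T^z_{n+1}\mathbf 1-e^{-n\Lambda}T^z_n\mathbf 1,\qquad\|A_n\|\le Ce^{-cn}.
\]
The entries of $A_n$ are defined for all $\omega$, continuous, and bounded by $Ce^{C|z|n}$. The path expansion, applied to $(U^{\bar z})^*U^z$, gives
\begin{equation}\label{An}
|A_n(\omega)(x,y)|\le Ce^{Cn-|x-y|},\qquad|A_n(\omega)(x,y)-A_n(\omega')(x,y)|\le Ce^{Cn-r},
\end{equation}
the latter if $\omega=\omega'$ within distance $r$ of $x$, or within distance $r$ of $y$.

To obtain decay that is uniform in $\omega$, let $b=\lfloor n/2\rfloor$, so that $A_n=e^{-b\Lambda}T^z_bA_{n-b}$. Couple $\omega_b$ with a stationary copy on an interval of radius $r=C'n$ around $x'$, where $C'$ is large. For all $x',y'$ and $\omega$,
\[
\E_\omega|A_{n-b}(\omega_b)(x',y')|\le\|A_{n-b}\|+C(1+n)e^{C|z|n-b}+Ce^{Cn-r}\le Ce^{-cn}.
\]
The entries of $U^z_b$ have the deterministic majorant $\min(e^{C|z|b},e^{Cb-|x'-x|})$, whose sum over $x'$ is at most $C(1+n)e^{C|z|n}$. On a smaller disc we conclude that $|A_n(\omega)(x,y)|\le Ce^{-cn}$ for every $\omega$. A weighted geometric mean of this bound and \eqref{An} gives the bounds in (ii) for $A_n$ and $j=0$, with an extra factor $e^{-cn}$. Summation and Cauchy's estimates prove (ii). Both sides of the eigenvalue equation are now continuous in $\omega$. Since $\nu^\Z$ has full support, the equation holds everywhere.

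For (iii), let $J=i[H_0,X]$. Then $\tr J=0$, $J\ne0$ and $i(H^{-z}-H^z)=2\sinh(z/2)J$. Taking $\tr$ in $L_zh_z=\Lambda h_z$ gives $\Lambda\tr h_z=2\sinh(z/2)\tr(Jh_z)$. Thus $\Lambda'(0)=0$ and $D=2\langle J,\chi\rangle$. The first-order part of the eigenvalue equation is $L\chi=-J$. Therefore
\[
D=2\langle\chi,\mathcal B\chi\rangle=\sum_{w,y}\mathbf E\int|\nabla_{w,a}\chi(0,y)|^2\nu(da)=\mathbf E\int\Tr(\nabla_{0,a}\chi)^2\nu(da),
\]
where the last step uses covariance. If $D=0$, then $\chi$ is non-random and translation invariant, so it commutes with $H_0$. Then $-J=i\mathcal V\chi$ has mean zero, which is false.

Finally, differentiating the series for $h_z$ gives $\chi=\lim_n\int_0^nT_sJ\,ds$, with convergence dominated as in (ii). So it suffices to show that $\Tr\nabla_{w,a}T_sJ=0$. Let $U,U'$ be the coupled propagators started from $\omega$ and $\omega^{w,a}$. The potentials differ at one site, so $\Tr|U'-U|\le2|\lambda|s$ by Duhamel's formula. By cyclicity,
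\[
\Tr(U'^*JU'-U^*JU)=\Tr J\big(U'(U'-U)^*+(U'-U)U^*\big)=\Tr J(U'U'^*-UU^*)=0.\qedhere
\]
\end{proof}

For small real $z$, (ii) and Schur's test give $\frac12\le h_z\le2$. By (i), for finitely supported $\varphi$,
\begin{equation}\label{mgf}
\tfrac14e^{t\Lambda(z)}\|e^{zX/2}\varphi\|^2\le\E_\omega\|e^{zX/2}U_t\varphi\|^2\le4e^{t\Lambda(z)}\|e^{zX/2}\varphi\|^2 .
\end{equation}
This proves \eqref{Lam}. Take $z=\pm\ell^{-1/2}$ and $\varphi=\delta_y$, and use $|U_s(x,y)|\le1$. For $q\ge2$, large $\ell$ and $s\le2\ell$ we get
\begin{equation}\label{off}
\big(\E_\omega|U_s(x,y)|^q\big)^{1/q}\le Ce^{-|x-y|/(q\sqrt\ell)}.
\end{equation}

\subsection{Local equilibrium from an arbitrary state}
A \emph{local observable} is a bounded $W\in\mathcal X_m$ for which there is a finite interval $I$ such that $W(\omega)$ depends only on $\omega|_I$, and $W(n,n')=0$ unless $n$ and $n'$ are supported in $I$. Its translate by $w$ is $W_w$, and we write $W_w(\varphi,\omega)=\langle\varphi^{\otimes m},W_w(\omega)\varphi^{\otimes m}\rangle$. We call $W$ \emph{centred} if $m=2$ and $\mathbf E\Tr W=0$.

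\begin{lem}\label{unit}
Let $\ell$ be large, $\omega\in\Omega$, $\|\varphi\|_2\le1$ and $\varphi_s=U_s\varphi$. Then $\E_\omega|\varphi_\ell(x)|^{2m}\le C\ell^{-m/2}$ for all $x$. If $W$ is centred and $I'$ is an interval with $|I'|\le\ell$, then
\[
\frac1\ell\int_\ell^{2\ell}\sum_{w\in I'}\big|\E_\omega W_w(\varphi_s,\omega_s)\big|\,ds\le C_W|I'|^{1/2}\ell^{-1}.
\]
\end{lem}
\begin{proof}
Let $\omega'$ be a coupled stationary copy of the noise. Let $\varphi'$ evolve in $\omega$ up to time $\ell/2$ and in $\omega'$ afterwards. Define $\rho\in\mathcal X_m$ by letting $\rho(\omega'_{\ell/2})$ be the conditional expectation of $\varphi_{\ell/2}^{\otimes m}(\varphi_{\ell/2}^{\otimes m})^*$ given $\omega'_{\ell/2}$. Then $\Tr|\rho|\le1$. For a local $W$ the Markov property gives $\E W_w(\varphi'_s,\omega'_s)=\langle\rho,T_{s-\ell/2}W_w\rangle$.

Except with probability $C_W\ell e^{-\ell/2}$, the two noises agree within distance $C'\ell$ of $I+w$ from time $\ell/2$ on. With $C'$ large, \eqref{loc} then gives
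\begin{equation}\label{forget}
\E_\omega W_w(\varphi_s,\omega_s)=\langle T^*_{s-\ell/2}\rho,W_w\rangle+O_W(\ell e^{-\ell/2}),\qquad\ell\le s\le2\ell.
\end{equation}
If $W$ is the projection onto $\delta_0^{\otimes m}$ and $s=\ell$, the main term is at most $\|T^*_{\ell/4}\rho\|\,\|T_{\ell/4}W_w\|\le C\ell^{-m/2}$ by Lemma \ref{nash}(i).

Now let $W$ be centred. We claim that $\sum_w|\langle A,W_w\rangle|^2\le C_W\mathcal D(A)$ for all $A\in\mathcal X_2$. For $A^1+A^2$ this is Cauchy--Schwarz, as each entry is seen by boundedly many translates. The number $\langle A^0,W_w\rangle$ is, up to conjugation, a linear combination of the $A^0(n,n)$ with $n$ supported in $I+w$. Its coefficients sum to zero. It is therefore bounded by the nearest-neighbour differences among these configurations, and \eqref{dir} proves the claim. Since $\int_{\ell/2}^\infty\mathcal D(T_s^*\rho)ds\le C\ell^{-1}$, Cauchy--Schwarz in $(s,w)$ and \eqref{forget} finish the proof.
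\end{proof}

\begin{prop}\label{LE}
Let $\ell$ be large, $R=\ell^{3/5}$, $\omega\in\Omega$, $\varphi\in\ell^2(\Z)$ and $\varphi_s=U_s\varphi$.

(i) There is a kernel $\epsilon_\ell\ge0$, independent of $\varphi$ and $\omega$, with $\sum_y\epsilon_\ell(y)\le C\ell^{-1}$ and
\[
\big(\E_\omega|\varphi_\ell(x)|^{2m}\big)^{1/m}\le C\ell^{-1/2}\sum_{|y-x|\le R}|\varphi(y)|^2+\sum_y\epsilon_\ell(x-y)|\varphi(y)|^2 .
\]

(ii) If $W$ is centred, then
\[
\frac1\ell\int_\ell^{2\ell}\sum_w\big|\E_\omega W_w(\varphi_s,\omega_s)\big|\,ds\le C_W\ell^{-1/10}\|\varphi\|_4^4 .
\]
\end{prop}
\begin{proof}
The right side of \eqref{off} has sum $O(\sqrt\ell)$ over all $y$, and sum $O(\ell^{-10})$ over $|y-x|>R$.

For (i), split $\varphi$ into its parts inside and outside $[x-R,x+R]$. Apply Lemma \ref{unit} to the first. For the second use \eqref{off} with $q=2m$, Minkowski's inequality and Cauchy--Schwarz.

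For (ii), partition $\Z$ into intervals $I_j$ of length $\lceil R\rceil$. Let $\varphi^j$ be the restriction of $\varphi$ to the $2R$-neighbourhood of $I_j$. For $w\in I_j$ replace $\varphi_s$ by $U_s\varphi^j$ in $W_w$. By \eqref{off} with $q=4$ and the inequalities of H\"older and Young, the total error is at most $C_W\ell^{3/2}\ell^{-10}\|\varphi\|_4^4$. By Lemma \ref{unit} and homogeneity, what remains is at most
\[
C_WR^{1/2}\ell^{-1}\sum_j\|\varphi^j\|_2^4\le C_WR^{3/2}\ell^{-1}\|\varphi\|_4^4.\qedhere
\]
\end{proof}

\section{Collision estimates}
Fix $T>0$ and $\beta\ge0$, on which constants may now depend. Let $N$ be large, $\theta=\beta N^{-1/4}$ and $v=\Lambda'(\theta)$. Theorems \ref{T1} and \ref{T2} use $\beta=0$. For random variables, $\|\cdot\|_p$ is the $L^p$ norm. Define
\[
\phi_t=e^{\theta X/2-t\Lambda(\theta)/2}\psi_t,\qquad\zeta_t(x)=|\phi_t(x)|^2,\qquad\bar\zeta_t(w)=\sum_xe^{-\alpha|x-w|}\zeta_t(x).
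\]
The equation for $\phi$ gives $|\partial_t\bar\zeta_t(w)|\le C\bar\zeta_t(w)$. Over a time $r\le2\ell$, the propagator of $\phi$ differs little from $U$, since by \eqref{loc}
\begin{equation}\label{untilt}
\big|e^{-r\Lambda(\theta)/2}U_r^\theta(x,y)-U_r(x,y)\big|\le C_\ell\,\theta\,e^{-|x-y|/2}.
\end{equation}

\subsection{A mild equation}
For small real $k$ let $\Gamma(k)=\Lambda(\theta+ik)-\Lambda(\theta)$ and
\[
Y_t(k)=\sum_{x,y}e^{ik(x+y)/2}\,\overline{\phi_t(x)}\,h_{\theta+ik}(\omega_t)(x,y)\,\phi_t(y).
\]
By Proposition \ref{eig}(i), $e^{-t\Gamma(k)}Y_t(k)$ is a martingale. By part (ii) it has integrable variation, so it is its initial value plus the compensated sum of its jumps. Writing $\Pc$ for the compensated Poisson measure, we get
\begin{equation}\label{Y}
Y_t(k)=e^{t\Gamma(k)}Y_0(k)+\int_{s\le t}e^{(t-s)\Gamma(k)}e^{ikw}\gamma_{s,w,a}(k)\,\Pc(ds,dw,da),
\end{equation}
where
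\[
\gamma_{s,w,a}(k)=\sum_{x,y}e^{ik((x+y)/2-w)}\,\overline{\phi_s(x)}\,\nabla_{w,a}h_{\theta+ik}(\omega_{s-})(x,y)\,\phi_s(y).
\]
Introduce the real quantities
\[
G_{s,w,a}=\langle\phi_s,\nabla_{w,a}\chi(\omega_{s-})\phi_s\rangle,\qquad q_s(w)=\int G_{s,w,a}^2\,\nu(da).
\]
The sum $\sum_wq_s(w)$ takes the place of the collision rate of the two-point motion. Proposition \ref{eig}(ii) and Taylor's formula give, for $j\le3$,
\begin{equation}\label{gam}
\gamma_{s,w,a}(k)=(\theta+ik)G_{s,w,a}+O\big((\theta+|k|)^2\bar\zeta_s(w)\big),\qquad|G_{s,w,a}|+|\partial_k^j\gamma_{s,w,a}|\le C\bar\zeta_s(w).
\end{equation}
Similarly, with $\hat\zeta_t(k)=\sum_xe^{ikx}\zeta_t(x)$,
\begin{equation}\label{jj}
\hat\zeta_t(k)-Y_t(k)=\sum_we^{ikw}\sigma_{t,w}(k),\qquad|\sigma_{t,w}(k)|\le C(\theta+|k|)\bar\zeta_t(w),\quad|\partial_k^j\sigma_{t,w}|\le C\bar\zeta_t(w).
\end{equation}

Fix an even Schwartz probability density $\eta$ that is positive on $[-1,1]$ and whose Fourier transform $\hat\eta$ is supported in $[-1,1]$. For $R$ larger than a constant $R_0$, and real $x$, put
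\[
\eta_R(x)=R^{-1}\eta(x/R),\qquad\zeta_t^R(x)=\sum_y\eta_R(x-y)\zeta_t(y),
\]
\[
K_r[f](x)=\frac1{2\pi}\int\hat\eta(Rk)e^{r\Gamma(k)}f(k)e^{-ikx}dk.
\]
Fourier inversion, \eqref{Y} and \eqref{jj} give the mild equation
\begin{equation}\label{mild}
\zeta^R_t(x)=K_t[Y_0](x)+\sum_wK_0[\sigma_{t,w}](x-w)+\int_{s\le t}K_{t-s}[\gamma_{s,w,a}](x-w)\,d\Pc=:I_1+I_2+I_3 .
\end{equation}
Throughout, $r=t-s$, $\tau=r+R^2$ and $Q_\tau(x)=\tau^{-1/2}(1+x^2/\tau)^{-1}$. Sums of $Q_\tau$ and $Q_\tau^2$ over a translate of $\Z$ are at most $C$ and $C\tau^{-1/2}$. The following bound is proved in Appendix B.

\begin{lem}\label{ker}
If $|f(k)|\le\epsilon+|k|$ and $|f'|,|f''|\le1$ for $|k|\le1/R$, then for $j=0,1$,
\[
|\partial_x^jK_r[f](x)|\le C\tau^{-j/2}(\epsilon+\tau^{-1/2})\,Q_\tau(x-vr).
\]
\end{lem}

\subsection{Moments and regularity}
\begin{prop}\label{mom}
For each integer $p\ge2$, all large $N$ and all $t\le NT$,
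\[
u(t):=\sum_x\|\zeta_t(x)\|_p^2\le C(1+t)^{-1/2},\qquad u_\infty(t):=\sup_x\|\zeta_t(x)\|_p^2\le C(1+t)^{-1}.
\]
\end{prop}
The same bounds then hold for $\bar\zeta$ and $\zeta^R$.

\begin{proof}
By \eqref{loc}, both quantities are bounded on bounded time intervals, uniformly in $N$.

\emph{Step 1: the smoothed density.} Kunita's inequality \cite[Theorem 4.4.23]{App} states that, for predictable $F$,
\[
\E\Big|\int F\,d\Pc\Big|^p\le C\,\E\Big(\int|F|^2\Big)^{p/2}+C\,\E\int|F|^p,
\]
where the integrals on the right are against the intensity. Set
\[
b(s,w)=(\theta+\tau^{-1/2})Q_\tau(x-w-vr)\|\bar\zeta_s(w)\|_p.
\]
This changes by a bounded factor over unit time intervals, so $\sup b^2\le C\int_0^t\sum_wb^2ds$ for $t\ge1$. Lemma \ref{ker}, \eqref{gam} and Minkowski's inequality therefore give
\begin{equation}\label{I3}
\|I_3\|_p^2\le C\int_0^t\sum_w(\theta^2+\tau^{-1})Q_\tau(x-w-vr)^2\|\bar\zeta_s(w)\|_p^2\,ds,\qquad t\ge1.
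\end{equation}
The same lemma gives
\begin{equation}\label{I12}
|I_1|\le CQ_{t+R^2}(x-vt),\qquad\|I_2\|_p\le C(\theta+R^{-1})\sum_wQ_{R^2}(x-w)\|\bar\zeta_t(w)\|_p .
\end{equation}

\emph{Step 2: removing the smoothing.} Take $R=\ell^{3/5}$. Condition on $\mathcal F_t$, and apply \eqref{untilt} and Proposition \ref{LE}(i) with $m=p$. This yields
\[
\|\zeta_{t+\ell}(x)\|_p\le C\ell^{1/10}\|\zeta_t^R(x)\|_p+\sum_y\epsilon'(x-y)\|\zeta_t(y)\|_p,\qquad\sum_y\epsilon'(y)\le C\ell^{-1}+C_\ell\theta^2 .
\]
Square, sum over $x$, and use Step 1. For $t\ge1$, and $N$ large depending on $\ell$,
\begin{equation}\label{rec}
u(t+\ell)\le C_\ell(1+t)^{-1/2}+C\ell^{-1}u(t)+C\ell^{1/5}\int_0^t(\theta^2\tau^{-1/2}+\tau^{-3/2})u(s)\,ds .
\end{equation}

\emph{Step 3: absorption.} Let $M=\sup_{t\le NT}(\ell+t)^{1/2}e^{-At/N}u(t)$, with $A\ge1$ to be chosen. Splitting the integral at $t/2$ gives
\[
\int_0^t(\theta^2\tau^{-1/2}+\tau^{-3/2})e^{-Ar/N}(\ell+s)^{-1/2}ds\le C(\beta^2A^{-1/2}+R^{-1})(\ell+t)^{-1/2}.
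\]
Hence $M\le C_\ell+C(\ell^{-2/5}+\ell^{1/5}\beta^2A^{-1/2})M$. Choose $\ell$ large and then $A$ large, so that the coefficient of $M$ is below $1/2$. This proves the bound on $u$.

For $u_\infty$, take suprema over $x$ in place of sums. In \eqref{I3}, use $u_\infty(s)$ for $s\ge t/2$. For $s<t/2$ use $Q_\tau^2\le\tau^{-1}$ and the bound on $u$. These early times contribute at most
\[
C\big(\theta^2(1+t)^{-1}+(1+t)^{-2}\big)(1+t)^{1/2}\le C(1+t)^{-1}.
\]
So $u_\infty$ satisfies \eqref{rec} with first term $C_\ell(1+t)^{-1}$ and with the integral restricted to $[t/2,t]$. The same absorption, with weight $\ell+t$, finishes the proof.
\end{proof}

\begin{lem}\label{reg}
Fix $\delta,\varepsilon>0$ and $R\ge R_0$. Let $f_N$ be probability densities on $\R$ whose total variation as functions tends to zero, and with $\int|y|f_N(y)dy\le\varepsilon\sqrt N$. Then
\[
\limsup_{N\to\infty}\ \sup_{x\in\R,\ \delta N\le t\le TN}\sqrt N\,\Big\|\sum_yf_N(y-x)\zeta_t(y)-\zeta^R_t(x)\Big\|_2\le C_\delta(R^{-1/2}+\varepsilon^{1/2}).
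\]
\end{lem}
\begin{proof}
With $\Delta=|x-x'|$, we first show that
\begin{equation}\label{hol}
\|\zeta^R_t(x)-\zeta^R_t(x')\|_2^2\le C_\delta N^{-1}\big(R^{-1}+N^{-1/2}(1+\Delta)\big).
\end{equation}
By Proposition \ref{mom} we may assume $\Delta^2\le\delta N/2$. Lemma \ref{ker} bounds the contributions of $I_1$ and $I_2$ by $C_\delta\Delta^2N^{-2}$ and $C_\delta(\theta^2+R^{-2})N^{-1}$. For $I_3$ use the $L^2$ isometry, with $j=1$ in Lemma \ref{ker} when $\tau\ge\Delta^2$ and $j=0$ otherwise. The times $s\le t/2$ contribute at most $C_\delta\Delta^2N^{-2}$, by the bound on $u$. The other times contribute, by the bound on $u_\infty$, at most
\[
C_\delta N^{-1}\int_{R^2}^\infty(\theta^2+\tau^{-1})\tau^{-1/2}\min(1,\Delta^2/\tau)\,d\tau\le C_\delta N^{-1}(\theta^2\Delta+R^{-1}).
\]
This proves \eqref{hol}.

Next, $\sum_y|f_N-f_N*\eta_R|(y-x)$ is at most $CR$ times the total variation of $f_N$. By the bound on $u_\infty$, we may thus replace $\sum_yf_N(y-x)\zeta_t(y)$ by $\int f_N(y)\zeta_t^R(x+y)dy$. Now integrate the square root of \eqref{hol} against $f_N$.
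\end{proof}

\subsection{Identification of the bracket}
For a function $F$ on $[0,T]\times\R$ write $F_s(w)=F(s/N,(w-vs)/\sqrt N)$.

\begin{prop}\label{BG}
If $F$ is continuous and vanishes at infinity, then for $t\le T$,
\[
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\E\Big|\frac1{\sqrt N}\int_0^{Nt}\sum_wF_s(w)\Big(q_s(w)-D\,\zeta_s^{\varepsilon\sqrt N}(w)^2\Big)ds\Big|=0 .
\]
\end{prop}
\begin{proof}
By Proposition \ref{mom}, for $t_1<t_2$,
\begin{equation}\label{coll}
N^{-1/2}\int_{Nt_1}^{Nt_2}\E\sum_w\zeta_s(w)^2\,ds\le C(\sqrt{t_2}-\sqrt{t_1}).
\end{equation}
The same holds with $q_s(w)$ or $\zeta^{\varepsilon\sqrt N}_s(w)^2$ as summand. So we may assume that $F$ has compact support in $(0,t)\times\R$.

\emph{Step 1: centred observables are negligible.} Let $W$ be a centred local observable and $V_s=N^{-1/2}\sum_wF_s(w)W_w(\phi_s,\omega_s)$. We show that $\int V_s\,ds\to0$ in $L^1$. Fix $\ell$ and put $\Xi_s=\ell^{-1}\int_\ell^{2\ell}V_{s+r}\,dr$. For large $N$ we have $\int_0^{Nt}V_s\,ds=\int_0^{Nt}\Xi_s\,ds$.

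Proposition \ref{mom} with $p=4$ gives $\|\Xi_s\|_2\le C_{F,W}N^{-1}$. The variables $\Xi_s-\E[\Xi_s|\mathcal F_s]$ are orthogonal at time separations above $2\ell$. Their integral therefore has second moment $O(\ell/N)$. By Proposition \ref{LE}(ii),
\[
\big|\E[\Xi_s|\mathcal F_s]\big|\le N^{-1/2}\big(C_{F,W}\ell^{-1/10}+o(1)\big)\sum_w\zeta_s(w)^2 .
\]
The deterministic term $o(1)$ tends to zero as $N\to\infty$ with $\ell$ fixed. It accounts for replacing $F_{s+r}$ by $F_s$ and for \eqref{untilt}. Use \eqref{coll}, and let $N\to\infty$ and then $\ell\to\infty$.

\emph{Step 2: the constant.} Fix $R\ge R_0$ and put $D_R=D/(1+\sum_x\eta_R(x)^2)$. On $\mathcal H_2$ consider
\[
\widehat W=\int\nabla_{0,a}\chi\otimes\nabla_{0,a}\chi\,\nu(da)-D_R\,\eta_R(X)\otimes\eta_R(X).
\]
Then $\widehat W_w(\phi_s,\omega_s)=q_s(w)-D_R\zeta_s^R(w)^2$ for almost every $s$. The trace of $A\otimes A$ on $\mathcal H_2$ is $\frac12((\Tr A)^2+\Tr A^2)$, and $\sum_x\eta_R(x)=1$ by Poisson summation. So Proposition \ref{eig}(iii) gives $\mathbf E\Tr\widehat W=0$.

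The entries of $\widehat W$ are continuous on the compact space $\Omega$, and their suprema are summable. Hence $\widehat W$ is a limit of centred local observables, in the norm given by the sum of the suprema of the entries. An error $\epsilon$ in this norm changes $\sum_w\widehat W_w(\phi_s,\omega_s)$, with bounded weights, by at most $C\epsilon\sum_w\zeta_s(w)^2$. By \eqref{coll}, Step 1 extends to $\widehat W$.

\emph{Step 3.} We may thus replace $q_s(w)$ by $D_R\zeta^R_s(w)^2$, for any fixed $R$. We have $D_R=D+O(R^{-1})$. Lemma \ref{reg} with $f_N=\eta_{\varepsilon\sqrt N}$ and Proposition \ref{mom} bound the remaining error by $C_F(R^{-1/2}+\varepsilon^{1/2})$. Let $R\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{T1}}
In this section and the next, $\beta=0$, so $\theta=v=0$ and $\phi=\psi$.

\begin{lem}\label{LLN}
If $F$ is bounded and continuous on $[0,t]\times\R$, then in $L^1$,
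\[
\frac1{\sqrt N}\int_0^{Nt}\sum_wF_s(w)q_s(w)\,ds\longrightarrow D\int_0^t\!\!\int F(s,y)g_s(y)^2\,dy\,ds .
\]
\end{lem}
\begin{proof}
Use \eqref{mild} with $R=\varepsilon\sqrt N$, at time $Ns$ and position $y\sqrt N$, where $s\in[\delta,t]$. Substituting $k/\sqrt N$ for $k$ shows that $\sqrt NI_1\to\eta_\varepsilon*g_s(y)$ uniformly. By \eqref{I12}, \eqref{I3} and Proposition \ref{mom},
\[
\sqrt N\|I_2\|_2\le C_\delta R^{-1},\qquad N\|I_3\|_2^2\le CN^{3/2}R^{-4}.
\]
Both tend to zero. Proposition \ref{BG} now proves the lemma for $F$ compactly supported in $(0,t)\times\R$.

Times near $0$ and $t$ are controlled by \eqref{coll}. To control large $|w|$, note that $\E\sum_xe^{|x|/\sqrt N}\zeta_s(x)\le C$ for $s\le Nt$, by \eqref{mgf}. For the block $B_j=[j\sqrt N,(j+1)\sqrt N)$ and $s\ge\delta N$, H\"older's inequality and Proposition \ref{mom} give
\[
\sum_{x\in B_j}\E\zeta_s(x)^2\le\Big(\sum_{x\in B_j}\E\zeta_s(x)\Big)^{2/3}\Big(\sum_{x\in B_j}\E\zeta_s(x)^4\Big)^{1/3}\le C_\delta e^{-2|j|/3}N^{-1/2}.
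\]
Since $q_s(w)\le C\sum_xe^{-\alpha|x-w|}\zeta_s(x)^2$, the region $|w|>A\sqrt N$ is negligible as $A\to\infty$.
\end{proof}

We use the martingale central limit theorem \cite[Theorem 7.1.4]{EK} in the following form. Suppose that square integrable martingales start at zero, have jumps bounded by constants tending to zero, and have predictable brackets converging in probability, at each time, to a continuous deterministic function. Then they converge weakly to the continuous Gaussian martingale with that bracket.

\begin{proof}[Proof of Theorem \ref{T1}]
Differentiate \eqref{Y} at $k=0$, using $\Gamma'(0)=0$ and \eqref{gam}. This gives
\[
\langle\psi_t,(X+\chi(\omega_t))\psi_t\rangle=\langle\psi_0,(X+\chi(\omega_0))\psi_0\rangle+\int_{s\le t}G_{s,w,a}\,d\Pc .
\]
The operator $\chi$ is uniformly bounded. So $\bar X_t$ differs by a bounded quantity from the martingale $M_t=\int_{s\le t}G\,d\Pc$, whose jumps are bounded. By Lemma \ref{LLN}, in $L^1$,
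\[
N^{-1/2}\langle M\rangle_{Nt}\longrightarrow D\int_0^t(4\pi Ds)^{-1/2}ds=\sqrt{Dt/\pi}.
\]
The martingale central limit theorem gives the first assertion. Taking expectations gives the second.
\end{proof}

\section{Proof of Theorem \ref{T2}}
Fix $R=R_0$ and $t>0$, and let $x=y\sqrt N$. By the bound on $u_\infty$,
\[
\Big\|\Phi_{Nt}(x)-\int_x^\infty\zeta^R_{Nt}(x')\,dx'\Big\|_2=O(N^{-1/2}).
\]
We integrate \eqref{mild}, taken at time $Nt$, over $(x,\infty)$. Since $\theta=0$, the functions $\sigma$ and $\gamma$ vanish at $k=0$. Integration replaces them by $\sigma(k)/(ik)$ and $\gamma(k)/(ik)$. These quotients and their first two derivatives are bounded by $C\bar\zeta(w)$, by \eqref{gam} and \eqref{jj}.

We have $\hat\eta(Rk)Y_0(k)=1+O(|k|)$ and $\Gamma(k)=-Dk^2/2+O(|k|^3)$. Hence the integral of $I_1$ differs from $\int_x^\infty g_{Nt}=\int_y^\infty g_t$ by at most
\[
\int\big|\hat\eta(Rk)e^{Nt\Gamma(k)}Y_0(k)-e^{-DNtk^2/2}\big|\frac{dk}{|k|}\le C\int(1+Ntk^2)e^{-cNtk^2}dk=O(N^{-1/2}).
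\]
The integral of $I_2$ is $O(N^{-1/2})$ in $L^2$, by Lemma \ref{ker} with $\epsilon=1$.

The integral of $I_3$ is a Poisson integral with integrand $K_r[\gamma_{s,w,a}/(ik)](x-w)$, where $r=Nt-s$. By Lemma \ref{ker}, this is at most $CQ_\tau(x-w)\bar\zeta_s(w)$ in modulus. For $\delta<t/2$, the times with $r\le\delta N$ therefore contribute a variance of at most $C_t\sqrt\delta\,N^{-1/2}$. For the other times we use $\gamma(k)/(ik)=G+O(|k|\bar\zeta_s(w))$. The same Fourier estimate as for $I_1$ shows that the integrand equals
\[
g_r(x-w)G_{s,w,a}+O\big(r^{-1}\bar\zeta_s(w)\big).
\]
By \eqref{coll}, the error has variance $O_\delta(N^{-3/2})$.

Thus the field in Theorem \ref{T2} equals
\[
N^{-1/4}\int_{s\le N(t-\delta)}g_{t-s/N}\big(y-w/\sqrt N\big)\,G_{s,w,a}\,d\Pc
\]
up to an error whose $L^2$ norm has $\limsup$ at most $C_t\delta^{1/4}$. A linear combination of such integrals, for finitely many points $(t_i,y_i)$, is the final value of a martingale with jumps $O_\delta(N^{-1/4})$. By Lemma \ref{LLN}, applied between consecutive times $t_i-\delta$, its bracket converges. The limit is the bracket of the same combination of the integrals
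\[
\sqrt D\int_0^{t_i-\delta}\!\!\int g_{t_i-s}(y_i-y')g_s(y')\,\xi(ds,dy').
\]
Apply the martingale central limit theorem and let $\delta\to0$. \qed

\section{Proof of Theorem \ref{T3}}
Now $\beta>0$. Define the continuous measure-valued process
\[
\mu^N_t(f)=\sum_x\zeta_{Nt}(x)f\big((x-vNt)/\sqrt N\big),\qquad t\le T.
\]
We first identify its limit and then return to $\Phi$. Let $\mathcal T$ be the class of real functions $f(y)=\int\check f(k)e^{iky}dk$ with $\check f\in C_c^\infty$. It is dense in $C_0(\R)$, is stable under differentiation and the heat semigroup, and contains the translates of $\eta_\varepsilon$.

\subsection{An approximate martingale problem}
Since $h_\theta\ge\frac12$, we have $\mu_t^N(1)\le2Y_{Nt}(0)$. The martingale $Y(0)$ has expected bracket at most $C\theta^2\sqrt N\le C$ at time $NT$, by \eqref{gam} and \eqref{coll}. So $\sup_{t\le T}\mu^N_t(1)$ is bounded in $L^2$.

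Let $f\in\mathcal T$. By \eqref{jj}, $\mu^N_t(f)$ differs from $\int\check f(k)e^{-ikv\sqrt Nt}Y_{Nt}(k/\sqrt N)dk$ by at most $C_fN^{-1/4}\mu_t^N(1)$. Moreover, locally uniformly in $k$,
\[
N\big(\Gamma(k/\sqrt N)-ivk/\sqrt N\big)\longrightarrow-Dk^2/2,\qquad\gamma_{s,w,a}(k/\sqrt N)=\theta G_{s,w,a}+O\big(N^{-1/2}\bar\zeta_s(w)\big).
\]
The differential form of \eqref{Y}, together with \eqref{coll} and Doob's inequality, yields
\begin{equation}\label{MP}
\mu^N_t(f)=f(0)+\frac D2\int_0^t\mu^N_s(f'')\,ds+M^N_t(f)+o(1).
\end{equation}
Here the supremum of the error over $t\le T$ tends to zero in $L^2$, and
\[
M_t^N(f)=\theta\int_{s\le Nt}f\Big(\frac{w-vs}{\sqrt N}\Big)G_{s,w,a}\,d\Pc,\qquad\langle M^N(f)\rangle_t=\frac{\beta^2}{\sqrt N}\int_0^{Nt}\sum_wf\Big(\frac{w-vs}{\sqrt N}\Big)^2q_s(w)\,ds .
\]
By Proposition \ref{mom} with $p=8$, the increment of the bracket over $[t',t]$ has $L^4$ norm at most $C_f|t-t'|^{1/2}$. The expected sum of the fourth powers of the jumps is at most $C_f\theta^4\int_0^{NT}u\,u_\infty\,ds=O(N^{-1})$.

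The brackets are thus tight in $C[0,T]$, by Kolmogorov's criterion. Martingales whose brackets are tight in $C[0,T]$ are tight \cite[Theorem VI.4.13]{JS}, and here their limits are continuous. Their fourth moments are bounded, by Kunita's inequality. By \eqref{MP}, $\mu^N(f)$ is tight in $C[0,T]$. The bound on the total mass extends this to all $f\in C_0(\R)$. Hence $\mu^N$ is tight as a continuous process of measures with the vague topology.

\subsection{The limit and the tail probability}
Let $\mu$ be a subsequential limit. Put $Z^\varepsilon_t(y)=\mu_t(\eta_\varepsilon(y-\cdot))$. This is the limit in law of
\[
Z^{\varepsilon,N}_t(y)=\sqrt N\,\zeta_{Nt}^{\varepsilon\sqrt N}\big(x_N(t,y)\big).
\]
Lemma \ref{reg}, with $R\to\infty$, gives $\|Z_t^\varepsilon(y)-Z_t^{\varepsilon'}(y)\|_2\le C_\delta(\varepsilon+\varepsilon')^{1/2}$ for $t\ge\delta$. So $\mu_t$ has a density $\widetilde Z_t=\lim_\varepsilon Z^\varepsilon_t$ for $t>0$. By Proposition \ref{mom} and Fatou's lemma, $\int\E\widetilde Z_t(y)^2dy\le Ct^{-1/2}$.

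We pass to the limit in \eqref{MP}. The moment bounds give uniform integrability, so
\[
M_t(f)=\mu_t(f)-f(0)-\frac D2\int_0^t\mu_s(f'')ds
\]
is a continuous martingale. By Proposition \ref{BG} and \eqref{coll}, $\langle M^N(f)\rangle_t$ is approximated in $L^1$ by $\beta^2D\int_0^t\int f^2(Z_s^{\varepsilon,N})^2dy\,ds$, as $N\to\infty$ and then $\varepsilon\to0$. The latter is a continuous functional of $\mu^N$ on sets of bounded total mass. Therefore
\[
\langle M(f)\rangle_t=\beta^2D\int_0^t\!\!\int f(y)^2\widetilde Z_s(y)^2\,dy\,ds,\qquad f\in\mathcal T.
\]
By density, $M$ extends to a continuous orthogonal martingale measure. Such a measure is, on an enlarged probability space, of the form $\beta\sqrt D\,\widetilde Z\,\xi$ with $\xi$ a white noise \cite{KoS}. To construct $\xi$, divide $M$ by $\beta\sqrt D\widetilde Z$ where $\widetilde Z>0$ and use an independent white noise elsewhere. Testing against $g_{t-s}*f$ shows that $\widetilde Z$ solves \eqref{SHE}.

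Let $Z$ be the chaos solution driven by the same $\xi$, and let $e(t)=\int\E(Z_t-\widetilde Z_t)^2dy$. Then $e(t)\le Ct^{-1/2}$ and $e(t)\le C\int_0^t(t-s)^{-1/2}e(s)ds$. Iteration gives $e=0$. Thus $\mu^N$ converges in law to $Z_t(y)dy$.

It remains to treat $\Phi$. Let $f_N(y)=\theta e^{-\theta y}\mathbf 1_{y\ge0}$ and $x=x_N(t,y)$. The quantity in Theorem \ref{T3} is exactly
\[
\sqrt N\sum_{x'}f_N(x'-x)\zeta_{Nt}(x').
\]
The density $f_N$ has total variation $2\theta$ and first moment $\theta^{-1}=o(\sqrt N)$. Apply Lemma \ref{reg} to $f_N$ and to $\eta_{\varepsilon\sqrt N}$, and let $R\to\infty$. The $L^2$ distance between this quantity and $Z_t^{\varepsilon,N}(y)$ then has $\limsup$ at most $C_t\varepsilon^{1/2}$. The finite dimensional distributions of $Z^{\varepsilon,N}$ converge to those of $\eta_\varepsilon*Z_t(y)$, which tends to $Z_t(y)$ in $L^2$ as $\varepsilon\to0$. Since $T$ was arbitrary, the theorem follows. \qed

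\appendix
\section{The modified norm}
\begin{proof}[Proof of Lemma \ref{hypo}]
Write $a_0=\|\mathcal AA^0\|$, $a_1=\|A^1\|$ and $a_2=\|A^2\|$. The operator $\mathcal V$ multiplies the entry $(n,n')$ by $\lambda\sum_x\omega(x)(n_x-n'_x)$. So it annihilates diagonal entries, and $\mathcal VA^1$ is linear in $\omega$. It follows that
\[
\mathbf E\mathcal VA^1=0,\qquad\mathcal B\mathcal VA^1=\mathcal VA^1,\qquad\|\mathcal VA^1\|^2\ge\lambda^2\operatorname{Var}(\nu)\,a_1^2 .
\]
Also $\mathcal A$ commutes with $\mathbf E$, and $\mathcal AA^0$ is off-diagonal. For $A$ in the domain of $\mathcal B$ we therefore have
\begin{align*}
(LA)^0&=(i\mathcal AA^1)^0,\\
(LA)^1&=i\mathcal AA^0+(i\mathcal AA^1)^1+(i\mathcal VA^2)^1,\\
(LA)^2&=i\mathcal VA^1+i\mathcal AA^2+(i\mathcal VA^2)^2-\mathcal BA^2 .
\end{align*}
Set $\Psi_1(A)=\operatorname{Re}\langle A^2,i\mathcal VA^1\rangle$ and $\Psi_2(A)=\operatorname{Re}\langle A^1,i\mathcal AA^0\rangle$. Along the flow $\partial_tA=LA$,
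\begin{align*}
\partial_t\|A\|^2&=-2\langle A,\mathcal BA\rangle\le-2a_2^2,\\
\partial_t\Psi_1&\ge ca_1^2-Ca_2(a_0+a_1+a_2),\\
\partial_t\Psi_2&\ge a_0^2-Ca_0(a_1+a_2)-Ca_1^2 .
\end{align*}
In the second line we used $\langle\mathcal BA^2,\mathcal VA^1\rangle=\langle A^2,\mathcal VA^1\rangle$.

Define $\mathcal E=\|A\|^2-\epsilon^2\Psi_1-\epsilon^3\Psi_2$. The cross terms satisfy
\[
\epsilon^2a_2a_0\le\epsilon^{1/2}a_2^2+\epsilon^{7/2}a_0^2,\quad\epsilon^2a_2a_1\le\epsilon a_2^2+\epsilon^3a_1^2,\quad\epsilon^3a_1a_0\le\epsilon^{5/2}a_1^2+\epsilon^{7/2}a_0^2 .
\]
For small $\epsilon$ we obtain $\partial_t\mathcal E\le-\frac12\epsilon^3\mathcal D$ and $\frac12\|A\|^2\le\mathcal E\le2\|A\|^2$. The integrated inequality extends to all $A$ by density.
\end{proof}

\section{A kernel bound}
\begin{proof}[Proof of Lemma \ref{ker}]
Let $\widetilde\Gamma(k)=\Gamma(k)-ivk=-\Lambda''(\theta)k^2/2+O(|k|^3)$. For $R_0$ large and $\theta$ small, on $|k|\le1/R$ we have
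\[
\operatorname{Re}\widetilde\Gamma\le-Dk^2/4,\qquad|\widetilde\Gamma'|\le C|k|,\qquad|\widetilde\Gamma''|\le C.
\]
Since $R|k|\le1$ on the support of $\hat\eta(Rk)$, the $l$-th derivative of $\hat\eta(Rk)e^{r\widetilde\Gamma(k)}$ is at most $C\tau^{l/2}e^{-c\tau k^2}$ for $l\le2$. By Leibniz's rule, the function $b(k)=(-ik)^j\hat\eta(Rk)e^{r\widetilde\Gamma(k)}f(k)$ satisfies
\[
\int\big(|b|+\tau^{-1}|b''|\big)dk\le C\tau^{-j/2}(\epsilon+\tau^{-1/2})\tau^{-1/2}.
\]
Now $2\pi\,\partial_x^jK_r[f](x)=\int b(k)e^{-ik(x-vr)}dk$. Bound this integral once directly and once after two integrations by parts, and combine the two bounds.
\end{proof}

\end{document}
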